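# The isomorphic classification of $BV^k$, $W^{k,1}$, $C^k$ and the Lipschitz-free spaces over $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge2$ the isomorphism class of each of the Banach spaces $BV^k([0,1]^n)$, $W^{k,1}([0,1]^n)$ and $C^k([0,1]^n)$ determines both $n$ and $k$. We also prove that the Lipschitz-free space $\mathcal F(\mathbb R^n)$ embeds isomorphically into $\mathcal F(\mathbb R^m)$ only if $n\le m$. In particular $BV(\mathbb R^2)\not\cong BV(\mathbb R^3)$, $C^1([0,1]^2)\not\cong C^1([0,1]^3)$ and $\mathcal F(\mathbb R^2)\not\cong\mathcal F(\mathbb R^3)$.

## 1. Introduction

Let $BV^k$ be the space of $W^{k-1,1}$ functions whose derivatives of order $k$ are finite measures. A. and Yu. Brudnyi [5] studied the Banach structure of a family of spaces containing $BV^k$ and constructed atomic preduals for them. We ask whether the Banach structure determines the number of variables and the order of smoothness. For $W^{k,p}$ with $1<p<\infty$ it does not, since all these spaces are isomorphic to $L^p$.

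### Previous results

At the endpoints, the known theorems separate one variable from several.

- Henkin [8] proved that $C^k([0,1]^n)\not\cong C[0,1]$ for $n\ge 2$, a result announced by Grothendieck. Kislyakov [13] proved that it is not a quotient of a $C(K)$ space.
- Pełczyński and Wojciechowski [17, 18] proved that, for $n\ge2$, neither $W^{k,1}$ nor $BV^k$ is isomorphic to a complemented subspace of a Banach lattice.
- Naor and Schechtman [15], building on Kislyakov's method, proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L^1$. Here $\mathcal F(M)$ is the canonical predual of $\mathrm{Lip}_0(M)$. Kania and Kąkol [10] recently excluded embeddings into $\mathcal F(\mathbb R\times\mathbb Z^d)$, which is the sum of $L^1$ and a Schur space.

None of these results distinguishes two variables from three. Hamad [7] recently classified the spaces $W^{k,1}(\mathbb R^n)$ up to isometry, and records the question whether an isomorphism determines $n\ge2$ and $k$. Whether $\mathcal F(\mathbb R^2)\cong\mathcal F(\mathbb R^3)$ is Problem 1 in [14]. The survey [2] calls this dimension problem "perhaps the most important one in Lipschitz-free space theory".

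### New results

Throughout, $n,m,k,s$ are positive integers and
$$r(n,k)=\binom{n+k-1}{k}$$
is the number of partial derivatives of order $k$ in $n$ variables. The domain $\Omega_n$ is $[0,1]^n$ or $\mathbb T^n$. For $BV^k$ and $W^{k,1}$ it may also be $\mathbb R^n$. Theorems A and B hold for real and for complex scalars.

**Theorem A.** *Let $X^k$ be one of the scales $BV^k$, $W^{k,1}$, $C^k$. Then $X^k(\Omega_n)$ is isomorphic to $X^s(\Omega_m)$ if and only if $(n,k)=(m,s)$ or $n=m=1$.*

This follows from stronger one-sided statements.

**Theorem B.**

1. *Let $X^k$ be $BV^k$ or $W^{k,1}$. If $X^k(\Omega_n)$ is isomorphic to a complemented subspace of $X^s(\Omega_m)$, then $n\le m$ and $r(n,k)\le r(m,s)$.*
2. *If $C^k(\Omega_n)$ is isomorphic to a quotient of $C^s(\Omega_m)$, then $r(n,k)\le r(m,s)$, and in case of equality $n\le m$.*

**Theorem C.** *The space $\mathcal F(\mathbb R^n)$ embeds isomorphically into $\mathcal F(\mathbb R^m)$ if and only if $n\le m$. For $n>m$ it does not embed into $\mathcal F(\mathbb R^m)\oplus Z$ for any Banach space $Z$ with the Schur property.*

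The corresponding question for the duals $\mathrm{Lip}_0(\mathbb R^n)$ is not settled here.

### Method

We represent an operator, or its action on high frequencies, by measures on the product of the two domains. We then localize at a point of this product. This leaves a linear map between two finite-dimensional spaces of tensors, and a dimension count finishes the proof.

Representing operators by measures is classical; see Kalton [9]. Localization works because multiplication by a smooth function commutes with the top derivative up to a compact operator, a fact also used by Bourgain [4]. For $BV^k$ we need a martingale form of Ornstein's non-inequality [16], which we prove by the argument of Kirchheim and Kristensen [12]. Its first use in Section 5 is related to the multiplier theorem of Bonami and Poornima [3].

## 2. Notation and tools

Until Section 6 the scalars are complex. The real case follows by complexification.

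Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $G=\mathbb T^n$ and $H=\mathbb T^m$, with Haar probability measures. Points of $G$ and $H$ are written $x$ and $y$, and $e_\ell(x)=e^{i\ell\cdot x}$. The push-forward of a measure to $H$ is denoted by $\pi_*$. Measures carry the total variation norm. The norm of $C^k$, $W^{k,p}$ or $BV^k$ is the sum of the appropriate norms of $D^jf$, $0\le j\le k$.

Let $E\subset(\mathbb C^n)^{\otimes k}$ and $F\subset(\mathbb C^m)^{\otimes s}$ be the spaces of symmetric tensors. Their dimensions are $r(n,k)$ and $r(m,s)$. We use the Hermitian norm $|\cdot|$ and the *bilinear* pairing $\langle\cdot,\cdot\rangle$, and $B^t$ denotes the transpose for this pairing. Thus $D^ke_\ell=i^k\ell^{\otimes k}e_\ell$. The cone
$$\Gamma=\{c\,\eta^{\otimes s}:c\in\mathbb C,\ \eta\in\mathbb R^m\}\subset F$$
is closed. The *polar* of a vector measure $\nu$ is $d\nu/d|\nu|$.

We use four known facts.

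**(K) Kernels.** Let $K$ be a compact metric space and let $V$ be a bounded operator from $L^1(\mathbb T^d)$ to the $F$-valued measures on $K$. There is a unique measure $\kappa=dz\otimes\kappa_z$ on $\mathbb T^d\times K$, the *kernel* of $V$, with $Vh=\int h(z)\kappa_z\,dz$ in the weak\* sense. For almost every $z$ we have $\|\kappa_z\|\le\|V\|$, and $\kappa_z$ is the weak\* limit of $V(1_Q/|Q|)$ as cubes $Q$ centred at $z$ shrink. This is the standard description of the dual of $L^1(\mathbb T^d;C(K))$.

**(M) Mikhlin's theorem.** A multiplier that is smooth off the origin and homogeneous of degree zero is of weak type $(1,1)$ on $H$. The constant depends only on bounds for finitely many of its derivatives on the unit sphere.

**(R) Alberti's rank-one theorem** [1]. If $u$ is a vector-valued $BV$ function, the singular part of $Du$ has polar of rank one. Apply this to $u=D^{s-1}g$. A symmetric tensor $a\otimes\eta$ with $\eta$ real is a multiple of $\eta^{\otimes s}$. Hence, for $g\in BV^s(H)$, the singular part of $D^sg$ has polar in $\Gamma$.

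**(DR) The De Philippis–Rindler theorem** [6]. Let $\mathcal A(D)$ be a homogeneous linear differential system with constant coefficients. If a vector measure $\nu$ satisfies $\mathcal A(D)\nu=0$, its singular part has polar in $\bigcup_{\eta\in\mathbb R^m,\,|\eta|=1}\ker\mathcal A(\eta)$.

The last three facts are needed only to compare spaces with $k\ne s$ and $n\ne m$.

Call a subset of $\mathbb R^n$ *thin* if a nonzero polynomial vanishes on it. Thin sets are Lebesgue null, finite unions of thin sets are thin, and $\mathbb Z^n$ is not thin.

**Lemma 1.** *(a) If $E_0$ is a proper subspace of $E$, then $\{\xi:\xi^{\otimes k}\in E_0\}$ is thin.*

*(b) If $n>m$ and $B:F\to E$ is linear, then $\{\xi:\xi^{\otimes k}\in B\Gamma\}$ is thin.*

*Proof.* For (a), use the polynomial $\langle w,\xi^{\otimes k}\rangle$, where $0\ne w\in E$ annihilates $E_0$.

For (b), every element of $\Gamma$ is $\zeta^{\otimes s}$ for some $\zeta\in\mathbb C^m$. The $n$ diagonal entries of $B\zeta^{\otimes s}$ are polynomials in $m<n$ variables, so they satisfy a nontrivial polynomial relation $Q=0$. Use $Q(\xi_1^k,\dots,\xi_n^k)$. ∎

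## 3. Operators on $C^s$

**Theorem 2.** *Suppose that $\dim E>\dim F$, or that $\dim E=\dim F$ and $n>m$. Then every bounded operator $S:C^s(H)\to W^{k,\infty}(G)$ satisfies*
$$\inf_{\xi\in\mathbb Z^n\setminus\{0\}}\ \limsup_{N\to\infty}\ \sup_{\|g\|_{C^s}\le1}|N\xi|^k\,|\widehat{Sg}(N\xi)|=0 .$$

*Proof.* By the Riemann–Lebesgue lemma we may replace $Sg$ by $Sg-\hat g(0)S1$, so assume $S1=0$. We have $\|g-\hat g(0)\|_{C^s}\le C\|D^sg\|_\infty$. Hence $D^sg\mapsto D^kSg$ is a bounded operator from a subspace of $C(H;F)$ to $L^\infty(G;E)$. Since $L^\infty$ is injective, it extends to $C(H;F)$.

Apply (K), coordinate by coordinate, to the adjoint of this extension. We obtain a finite positive measure $\sigma$ on $G\times H$ and a Borel field of linear maps $B(x,y):F\to E$ of norm at most one such that
$$\int_G\langle u(x),D^kSg(x)\rangle\,dx=\int\langle u(x),B(x,y)D^sg(y)\rangle\,d\sigma\qquad(u\in C(G;E)).\tag{3.1}$$

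Fix $\xi\in\mathbb Z^n\setminus\{0\}$. The $G$-marginal of $\sigma$ is absolutely continuous, so
$$\int e_{-N\xi}(x)\,\phi(x,y)\,d\sigma\to0\quad\text{uniformly for $\phi$ in compact subsets of }L^1(\sigma).\tag{3.2}$$
For $P\in L^1(\sigma;F)$ put
$$[P]=\limsup_{N\to\infty}\ \sup_{\|g\|_{C^s}\le1}\Big|\int e_{-N\xi}(x)\,\langle P(x,y),D^sg(y)\rangle\,d\sigma\Big| .$$
This is a seminorm, and $[P]\le\|P\|_{L^1(\sigma)}$. By (3.1), the upper limit in the theorem equals $[B^tu]$, where from now on $u=\xi^{\otimes k}/|\xi|^k$.

**Step 1.** *If $w:G\times H\to E$ is Borel, $\langle w,\xi^{\otimes k}\rangle=0$ and $B^tw\in L^1(\sigma;F)$, then $[B^tw]=0$.*

By truncation we may assume that $w$ is bounded. By density and linearity we may then assume that $w=e_{-q}(x)\beta(y)w_0$, with $\beta$ smooth and $\langle w_0,\xi^{\otimes k}\rangle=0$.

The map $g\mapsto D^s(\beta g)-\beta D^sg$ involves only derivatives of $g$ of order less than $s$. It is therefore compact from $C^s(H)$ to $C(H;F)$. By (3.2) we may replace $\beta D^sg$ by $D^s(\beta g)$ in the definition of $[B^tw]$. By (3.1) the integral becomes
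$$i^k\,\langle w_0,(q+N\xi)^{\otimes k}\rangle\ \widehat{S(\beta g)}(q+N\xi)=O(N^{k-1})\,O(N^{-k}),$$
uniformly in $g$. This proves Step 1.

**Step 2.** *Let $Z_1=\{(x,y):\xi^{\otimes k}\notin B(x,y)F\}$. Then $[1_{Z_1}B^tu]=0$.*

On $Z_1$ let $v$ be the component of $\xi^{\otimes k}$ orthogonal to $BF$, and put $z=\bar v/|v|^2$. Then $z$ is Borel, $B^tz=0$ and $\langle z,\xi^{\otimes k}\rangle=1$. Apply Step 1 to $w=1_{Z_1}(u-|\xi|^kz)$.

**Step 3.** *Let $Z_2$ be the set where $B$ is invertible and $\xi^{\otimes k}\notin B\Gamma$. Then $[1_{Z_2}B^tu]=0$.*

If $\dim E>\dim F$, as in Theorem C, then $Z_2$ is empty and this step can be skipped.

On $Z_2$ put $v=B^{-1}\xi^{\otimes k}/|B^{-1}\xi^{\otimes k}|$, so that $v\notin\Gamma$. Step 1 with $w=(B^t)^{-1}P$ gives
$$[P]=0\quad\text{if $P$ vanishes off $Z_2$ and }\langle P,v\rangle=0 .\tag{3.3}$$
For a Borel set $A\subset Z_2$ put
$$\rho_N=\pi_*(e_{-N\xi}1_A\sigma),\qquad \delta(A)=\limsup_N\|\rho_N\|.$$
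It suffices to prove that $\delta(A)=0$ for all $A$. Indeed, this gives $[1_AP]=0$ for constant $P$, and simple functions are dense.

Since $\delta\le\sigma$, the set function $\delta$ is subadditive over countable partitions. So we may assume that $\operatorname{dist}(v,\Gamma)\ge\gamma>0$ on $A$. Given $\varepsilon\in(0,1)$, we shall prove
$$\delta(A)\le C\sqrt\varepsilon\,\sigma(A),\qquad C=C(\gamma,m,s).\tag{3.4}$$
In proving (3.4) we may partition twice more and assume the following.

- There is a unit tensor $v_0$ with $\operatorname{dist}(v_0,\Gamma)\ge\gamma$ and $|v-v_0|\le\varepsilon$ on $A$.
- Either $\pi_*(1_A\sigma)$ is singular, or it has a density between $c1_{H_0}$ and $2c1_{H_0}$ for some $c>0$ and some Borel set $H_0$.

Let $(P_j)$ be an orthonormal basis of $\{P:\langle P,v_0\rangle=0\}$, and put $p_j(\eta)=\langle P_j,\eta^{\otimes s}\rangle$. For real unit vectors $\eta$,
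$$\sum_j|p_j(\eta)|^2=\operatorname{dist}(\eta^{\otimes s},\mathbb Cv_0)^2=\operatorname{dist}(v_0,\mathbb C\eta^{\otimes s})^2\ge\gamma^2.\tag{3.5}$$
On $A$, the field $P_j-\langle P_j,v\rangle\bar v$ annihilates $v$ and is within $\varepsilon$ of $P_j$. So (3.3) gives $[1_AP_j]\le\varepsilon\sigma(A)$. By the Hahn–Banach theorem, for large $N$ there are $F$-valued measures $\nu_{j,N}$ on $H$ with
$$\int\langle P_j,D^sg\rangle\,d\rho_N=\int\langle D^sg,d\nu_{j,N}\rangle\quad(g\in C^s(H)),\qquad\|\nu_{j,N}\|\le C\varepsilon\sigma(A).\tag{3.6}$$

*The singular case.* The identities (3.6) form a homogeneous differential system for the measure $(\rho_N,(\nu_{j,N})_j)$. By (DR), the polar $(a,(b_j))$ of its singular part satisfies $p_j(\eta)a=\langle b_j,\eta^{\otimes s}\rangle$ for all $j$ and some real unit vector $\eta$. By (3.5), $\gamma|a|\le\sum_j|b_j|$. Since $\rho_N$ is singular, it follows that $\|\rho_N\|\le C\varepsilon\sigma(A)$.

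*The absolutely continuous case.* Write $\rho_N=h_N\,dy$, so that $|h_N|\le2c1_{H_0}$. For $\eta\in\mathbb Z^m\setminus\{0\}$, (3.6) gives
$$\hat h_N(\eta)=\frac{\sum_j\overline{p_j(\eta)}\,\langle\eta^{\otimes s},\hat\nu_{j,N}(\eta)\rangle}{\sum_j|p_j(\eta)|^2}.$$
Convolve with an approximate identity, apply (M) using (3.5), and pass to the limit. This gives
$$|\{|h_N-\hat h_N(0)|>t\}|\le C\varepsilon\sigma(A)/t .$$
Also $\hat h_N(0)\to0$ by (3.2). Hence
$$\delta(A)\le t|H_0|+2cC\varepsilon\sigma(A)/t.$$
Take $t=c\sqrt\varepsilon$ and use $c|H_0|\le\sigma(A)$. This proves (3.4), and Step 3 follows.

**Step 4. Choice of $\xi$.** The sets $Z_1,Z_2$ make sense for every real $\xi\neq0$. Let $Z(\xi)$ be the complement of their union. Steps 2 and 3 give $[B^tu]\le\sigma(Z(\xi))$ for integer $\xi$.

The condition $(x,y)\in Z(\xi)$ is jointly Borel and depends on $\xi$ only through $\xi/|\xi|$. Fix $(x,y)$. If $B$ is not onto, the condition says that $\xi^{\otimes k}\in BF$. If $B$ is onto, then our hypothesis implies that $B$ is invertible and $n>m$, and the condition says that $\xi^{\otimes k}\in B\Gamma$. In both cases it defines a closed set of directions, which is null by Lemma 1.

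By Fubini's theorem there is a real unit vector $\xi_0$ with $\sigma(Z(\xi_0))=0$. Choose integer vectors $\xi_j$ with $\xi_j/|\xi_j|\to\xi_0$. By closedness, $1_{Z(\xi_j)}\to0$ off $Z(\xi_0)$. Hence $\sigma(Z(\xi_j))\to0$. ∎

## 4. A martingale form of Ornstein's non-inequality

Let $\Xi$ be the set of primitive vectors of $\mathbb Z^n$. A *test* is a finite sequence $(\xi_j,d_j)_{j=1}^J$, where $\xi_j\in\Xi$ and
$$d_j(\theta)=b_j(\theta_1,\dots,\theta_{j-1})\cos\theta_j\qquad(\theta\in\mathbb T^J)$$
for complex trigonometric polynomials $b_j$. We write $\mathbb E$ for integration over $\theta$.

**Lemma 3.** *Let $(u_\xi)_{\xi\in\Xi}$ and $(v_\xi)_{\xi\in\Xi}$ be families in finite-dimensional normed spaces $U$ and $V$. Suppose that for some $C$ and all tests*
$$\mathbb E\Big|\sum_jd_jv_{\xi_j}\Big|\le C\,\mathbb E\Big|\sum_jd_ju_{\xi_j}\Big|.$$
*Then there is a linear map $B:U\to V$ with $Bu_\xi=v_\xi$ for all $\xi\in\Xi$.*

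*Proof.* Let $W\subset U\times V$ be the span of the vectors $z_\xi=(u_\xi,v_\xi)$, and put $\Phi(u,v)=C|u|-|v|$. It suffices to prove that $\Phi\ge0$ on $W$, for then $W$ is the graph of a linear map on a subspace of $U$.

For $w\in W$ define
$$\Psi_0(w)=\inf_{\text{tests}}\mathbb E\,\Phi\Big(w+\sum_jd_jz_{\xi_j}\Big).$$
The hypothesis gives $\Psi_0(0)=0$. Hence $\Psi_0$ is finite, Lipschitz and positively homogeneous, and $\Psi_0\le\Phi$. By $L^1$-approximation, the infimum does not change if we allow bounded Borel functions $b_j$.

We claim that
$$\Psi_0(w)\le\int_{\mathbb T}\Psi_0(w+b\cos t\ z_\xi)\,dt\qquad(b\in\mathbb C,\ \xi\in\Xi).$$
Split $\mathbb T$ into short arcs. For each arc choose a test that is nearly optimal for $w+b\cos t\ z_\xi$ at one point $t$ of the arc. Start with the step $(\xi,b\cos\theta_1)$. Then run the chosen tests one after another in new variables, each multiplied by the indicator that $\theta_1$ lies in its arc. The Lipschitz bounds give the claim.

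A continuous function on $\mathbb R$ with this sub-mean property is convex, as one sees by mollifying and using Taylor's formula. So $\Psi_0$ is convex on every real line parallel to some $z_\xi$ or $iz_\xi$. Choose a real basis $w_1,\dots,w_R$ of $W$ among these vectors, and define successively
$$\Psi_j(w)=\lim_{t\to+\infty}\big(\Psi_{j-1}(w+tw_j)-t\Psi_{j-1}(w_j)\big).$$

Suppose that $\Psi_{j-1}$ is Lipschitz, positively homogeneous and convex in each basis direction. Then the expression under the limit is convex and bounded for $t\ge0$, so it is nonincreasing. Thus the limit exists and $\Psi_j\le\Psi_{j-1}$. The function $\Psi_j$ inherits the three properties, and
$$\Psi_j(w+tw_j)=\Psi_j(w)+t\Psi_{j-1}(w_j)\qquad(t\in\mathbb R).$$
The later functions $\Psi_{j+1},\dots,\Psi_R$ have the same constant slope in the direction $w_j$.

Therefore $\Psi_R$ is a real-linear minorant of $\Phi$. Since $\Phi$ is even, $2\Phi(w)\ge\Psi_R(w)+\Psi_R(-w)=0$. ∎

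## 5. Factorization through $BV^s$

**Theorem 4.** *Let $Y$ be $W^{s,1}(H)$ or $BV^s(H)$. Suppose that $T:W^{k,1}(G)\to Y$ and $S:Y\to BV^k(G)$ are bounded and that $STf=f$ for all $f$. Then $n\le m$ and $\dim E\le\dim F$.*

No weak\* continuity is assumed. The case $n=1$ is trivial, so let $n\ge2$.

An operator on $W^{k,1}$ need not be given by a kernel acting on $D^kf$. We first show that it has an asymptotic kernel in each fixed direction.

**Lemma 5.** *For each $\xi\in\Xi$ there is a finite $F$-valued measure $\kappa_\xi$ on $G\times H$, with polar in $\Gamma$, such that for every $q\in\mathbb Z^n$*
$$\big\|(iN)^{-k}D^sTe_{q+N\xi}-\pi_*(e_{q+N\xi}\,\kappa_\xi)\big\|\to0\qquad(|N|\to\infty).$$

*Proof.* After an automorphism of $G$ we may assume that $\xi=(1,0,\dots,0)$. Write $x=(t,x')$. Since $W^{k,1}(G)$ is separable, there is a finite measure $\mu\ge dy$ on $H$ with $D^sTf\ll\mu$ for all $f$.

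*Construction.* For $R\ge1$ let $I_R=(R+\partial_t)^{-k}$. On $L^1(\mathbb T)$ we have $\|(R+\partial_t)^{-1}\|\le1/R$. Hence $\|\partial_t^jI_R\|\le2^jR^{j-k}$ for $0\le j\le k$. For smooth $\varphi(x')$ this gives
$$\|I_Rh\otimes\varphi\|_{W^{k,1}}\le(2^k\|\varphi\|_1+C_\varphi/R)\,\|h\|_1 .\tag{5.1}$$
Let $\nu_{\varphi,R}$ be the kernel, on $\mathbb T\times H$, of the operator $h\mapsto D^sT(I_Rh\otimes\varphi)$.

The symbol of $I_R-I_1$ at frequency $p$ is $O(|p|^{-k-1})$. So $I_R-I_1$ is convolution with a function $w_R\in W^{k,2}(\mathbb T)\subset W^{k,1}(\mathbb T)$. Consequently
$$\nu_{\varphi,R}-\nu_{\varphi,1}=dt\otimes D^sT\big(w_R(\cdot-t)\otimes\varphi\big)\ll dt\otimes\mu .$$
Thus the singular part $\nu_\varphi$ of $\nu_{\varphi,R}$ with respect to $dt\otimes\mu$ does not depend on $R$. It is linear in $\varphi$. Letting $R\to\infty$ in (5.1) gives
$$\|\nu_\varphi\|\le2^k\|T\|\,\|\varphi\|_1 .$$
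So $\varphi\mapsto\nu_\varphi$ extends to a bounded operator on $L^1(\mathbb T^{n-1})$. Let $\kappa_\xi$ be its kernel, a measure on $\mathbb T^{n-1}\times\mathbb T\times H=G\times H$.

*The limit.* For $(p,q')\in\mathbb Z\times\mathbb Z^{n-1}$ and $\varphi=e_{q'}$,
$$(1+ip)^{-k}D^sTe_{(p,q')}-\pi_*(e_{(p,q')}\kappa_\xi)=\pi_*\big(e^{ipt}(\nu_{\varphi,1}-\nu_\varphi)\big).$$
The right side is a Fourier coefficient of a fixed element of $L^1(\mathbb T;L^1(\mu;F))$. It therefore tends to zero in norm as $|p|\to\infty$. Taking $p=q_1+N$ gives the stated limit.

*The polar.* By (K), almost every fibre of $\nu_{\varphi,1}$ over $t$ is a weak\* limit of measures $D^sg_j$, with $(g_j)$ bounded in $BV^s$. By compactness this fibre equals $D^sg$ for some $g\in BV^s(H)$.

The measure $\nu_\varphi$ is the restriction of $\nu_{\varphi,1}$ to a $dt\otimes\mu$-null set. Almost all sections of that set are Lebesgue null. By (R), the polar of $\nu_\varphi$ lies in $\Gamma$.

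Write $\kappa_\xi=a|\kappa_\xi|$ and disintegrate $|\kappa_\xi|=\alpha(dz)\otimes\alpha_z(dx')$ over $z=(t,y)$. We have shown that, for each smooth $\varphi$,
$$\int\varphi(x')\,a(x',z)\,d\alpha_z(x')\in\Gamma\quad\text{for $\alpha$-almost every }z .$$
Use a countable uniformly dense set of functions $\varphi$ and the closedness of $\Gamma$. For almost every $z$ the inclusion then holds for all continuous $\varphi$, and hence for indicators of balls. Differentiation with respect to $\alpha_z$ gives $a\in\Gamma$ almost everywhere. ∎

*Proof of Theorem 4.* Since $\Xi$ is countable, we can write $\kappa_\xi=a_\xi\rho$ with one finite positive measure $\rho$ and integrable functions $a_\xi:G\times H\to\Gamma$.

**Step 1. Localization.** For a trigonometric polynomial $\chi(x,y)=\sum_qe_q(x)\chi_q(y)$, define a bounded operator $T^\chi:W^{k,1}(G)\to Y$ by
$$T^\chi f=\sum_q\chi_q\,T(e_qf).$$
The functions $N^{-k}e_{q+N\xi}$ tend weakly to zero in $W^{k,1}$, and the inclusion $Y\subset W^{s-1,1}$ is compact. So Lemma 5 and the Leibniz rule give, as $|N|\to\infty$,
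$$\|N^{-k}T^\chi e_{q+N\xi}\|_{W^{s-1,1}}\to0,\qquad\big\|(iN)^{-k}D^sT^\chi e_{q+N\xi}-\pi_*(\chi\, e_{q+N\xi}\,a_\xi\rho)\big\|\to0 .\tag{5.2}$$

Put
$$\omega_\chi(\ell)=\widehat{ST^\chi e_\ell}(\ell)\qquad(\ell\in\mathbb Z^n).$$
This function is bounded, because $(1+|\ell|^k)|\hat f(\ell)|\le\|f\|_{BV^k}$. It depends linearly on $\chi$, and $\omega_1\equiv1$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For bounded functions $\Theta$ on $\mathbb Z^n\times(\mathbb Z\setminus\{0\})$ define the mean
$$\mathsf M\Theta=\lim_{L\to\mathcal U}\frac1{(2L+1)^n}\sum_{|q|_\infty\le L}\ \lim_{N\to\mathcal U}\frac{\Theta(q,N)+\Theta(q,-N)}2 .$$
Set $\lambda_\xi(\chi)=\mathsf M[\omega_\chi(q+N\xi)]$. The mean is invariant under translations of $q$ and under changes of sign. Hence
$$\mathsf M\big[\omega_\chi(\ell\pm(q+N\xi))\big]=\lambda_\xi(\chi)\qquad(\ell\in\mathbb Z^n).\tag{5.3}$$

**Step 2. The main inequality.** *For every test and every $\chi$,*
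$$\mathbb E\Big|\sum_jd_j\,\lambda_{\xi_j}(\chi)\,\xi_j^{\otimes k}\Big|\le\|S\|\min(K_1,K_2),\tag{5.4}$$
*where*
$$K_1=\|T^\chi\|\ \mathbb E\Big|\sum_jd_j\xi_j^{\otimes k}\Big|,\qquad K_2=\int|\chi(x,y)|\ \mathbb E\Big|\sum_jd_j\,a_{\xi_j}(x,y)\Big|\,d\rho .$$

Take parameters $(q_j,N_j)\in\mathbb Z^n\times(\mathbb Z\setminus\{0\})$ for $1\le j\le J$. Put
$$\ell_j=q_j+N_j\xi_j,\qquad \ell(p)=\sum_jp_j\ell_j\quad(p\in\mathbb Z^J),\qquad \Lambda x=(\ell_j\cdot x)_{j\le J}\in\mathbb T^J.$$
For $\theta\in\mathbb T^J$ define
$$f_\theta=\sum_j\ \sum_{p\in\operatorname{supp}\hat d_j}\hat d_j(p)\,e^{ip\cdot\theta}\,(ip_jN_j)^{-k}\,e_{\ell(p)} .$$
If $p\in\operatorname{supp}\hat d_j$, then $p_j=\pm1$ and all later coordinates of $p$ vanish. So $\ell(p)=q+p_jN_j\xi_j$, where $q$ depends only on $p$, $q_j$ and the parameters of index less than $j$.

We write $o(1)$ for an error bounded, uniformly in $\theta$, by a sum $\sum_j\varepsilon_j$ of the following kind. Each $\varepsilon_j\ge0$ depends only on the parameters of index at most $j$, and tends to zero as $|N_j|\to\infty$ with the other parameters fixed.

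Termwise differentiation and (5.2) give
$$\|f_\theta\|_{W^{k,1}}=\int_G\Big|\sum_jd_j(\theta+\Lambda x)\,\xi_j^{\otimes k}\Big|\,dx+o(1),$$
$$\|T^\chi f_\theta\|_Y\le\int|\chi|\,\Big|\sum_jd_j(\theta+\Lambda x)\,a_{\xi_j}(x,y)\Big|\,d\rho+o(1).$$
Integration in $\theta$ removes the shift $\Lambda x$. Therefore
$$\mathbb E\|T^\chi f_\theta\|_Y\le\min(K_1,K_2)+o(1).\tag{5.5}$$

Let $\tau_hf=f(\cdot+h)$. Checking on characters shows that the Fourier multiplier $\omega_\chi(D)$ satisfies
$$\omega_\chi(D)f=\int_G\tau_{-h}ST^\chi\tau_hf\,dh$$
for trigonometric polynomials $f$, with the integral taken in $L^1$. Since $\tau_hf_\theta=f_{\theta+\Lambda h}$, it follows that
$$\mathbb E\|D^k\omega_\chi(D)f_\theta\|_1\le\|S\|\,\mathbb E\|T^\chi f_\theta\|_Y .$$
Differentiate termwise on the left and use (5.5). This yields
$$\mathbb E\Big|\sum_j\sum_p\hat d_j(p)\,\omega_\chi(\ell(p))\,e^{ip\cdot\theta}\,\xi_j^{\otimes k}\Big|\le\|S\|\min(K_1,K_2)+o(1).\tag{5.6}$$

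The left side is a bounded function of the parameters, so we may truncate the $\varepsilon_j$ and assume that they are bounded. Apply $\mathsf M$ in $(q_J,N_J)$, then in $(q_{J-1},N_{J-1})$, and so on. This annihilates the error. By (5.3), the iterated mean of $\omega_\chi(\ell(p))$ is $\lambda_{\xi_j}(\chi)$ for $p\in\operatorname{supp}\hat d_j$. The left side of (5.6) is a seminorm of the finitely many numbers $\omega_\chi(\ell(p))$, so Jensen's inequality gives (5.4).

**Step 3. The number $\lambda_\xi(\chi)$ does not depend on $\xi$.** Fix $\chi$. The bound by $K_1$ and Lemma 3 give a linear map $L:E\to E$ with
$$L\xi^{\otimes k}=\lambda_\xi(\chi)\,\xi^{\otimes k}\qquad(\xi\in\Xi).$$
So for every $\xi\in\mathbb Z^n$ the tensor $\xi^{\otimes k}$ lies in one of the finitely many eigenspaces of $L$. If all of them were proper, Lemma 1(a) would make $\mathbb Z^n$ thin. Hence $L$ is scalar.

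Write $\lambda(\chi)$ for the common value. The functional $\lambda$ is linear, and $\lambda(1)=1$.

**Step 4. Passage to a point.** The bound by $K_2$ now reads
$$|\lambda(\chi)|\ \mathbb E\Big|\sum_jd_j\xi_j^{\otimes k}\Big|\le\|S\|\int|\chi|\ \mathbb E\Big|\sum_jd_j\,a_{\xi_j}\Big|\,d\rho .\tag{5.7}$$
A test with one step shows that $\lambda$ is bounded for the norm of $L^1(|a_\xi|\rho)$. So $\lambda(\chi)=\int\chi\, b\,d\rho$ for some $b\in L^1(\rho)$, and $\int b\,d\rho=1$.

By density, (5.7) extends to bounded Borel functions $\chi$. Consequently, for each test,
$$|b(x,y)|\ \mathbb E\Big|\sum_jd_j\xi_j^{\otimes k}\Big|\le\|S\|\ \mathbb E\Big|\sum_jd_j\,a_{\xi_j}(x,y)\Big|\tag{5.8}$$
holds $\rho$-almost everywhere. Only countably many tests have coefficients in $\mathbb Q+i\mathbb Q$. Choose a point $(x,y)$ with $b(x,y)\ne0$ at which (5.8) holds for all of them. By continuity it holds there for every test.

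Lemma 3 now gives a linear map $B:F\to E$ with $Ba_\xi(x,y)=\xi^{\otimes k}$ for all $\xi\in\Xi$. Thus $\xi^{\otimes k}\in B\Gamma$ for all $\xi\in\mathbb Z^n$. By Lemma 1(a), $B$ is onto, so $\dim E\le\dim F$. By Lemma 1(b), $n\le m$. ∎

## 6. Proofs of Theorems A, B and C

Fix $\varphi\in C_c^\infty(\mathbb R^n)$ with $\sum_z\varphi(\cdot+z)=1$. Here and below $z$ runs over $2\pi\mathbb Z^n$.

**Lemma 6.** *Let $X$ be $C^k$, $W^{k,1}$ or $BV^k$. For fixed $n$, each of the spaces $X(\Omega_n)$ is isomorphic to a complemented subspace of each of the others.*

*Proof.* Higher-order reflection and a cutoff give a bounded linear extension operator from $[0,1]^n$ to $\mathbb T^n$ or $\mathbb R^n$. So the space on the cube is complemented in the others.

Let $Q$ be a cube containing $\operatorname{supp}\varphi$ in its interior. Restriction of periodic functions to $Q$ has the left inverse $g\mapsto\sum_z(\varphi g)(\cdot+z)$. So $X(\mathbb T^n)$ is complemented in $X(Q)\cong X([0,1]^n)$.

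It remains to embed $X(\mathbb R^n)$ complementably in $X([0,1]^n)$ when $X$ is $W^{k,1}$ or $BV^k$. Choose homotheties $A_z$, of ratios $t_z\le1$, that map $Q$ onto disjoint subcubes of $[0,1]^n$. The operator
$$Uf=\sum_zt_z^{\,k-n}\,\big(\varphi\, f(\cdot+z)\big)\circ A_z^{-1}$$
is bounded by scaling.

Choose $\psi\in C_c^\infty(\operatorname{int}Q)$ equal to $1$ on $\operatorname{supp}\varphi$, and a ball $O\subset Q\setminus\operatorname{supp}\varphi$. Let $\Pi$ be the $L^2(O)$-orthogonal projection onto the polynomials of degree less than $k$; it is also bounded on $L^1(O)$. For $g\in X([0,1]^n)$ put
$$g_z=t_z^{\,n-k}\,g\circ A_z,\qquad Vg=\sum_z\big(\psi\,(g_z-\Pi g_z)\big)(\cdot-z).$$
The Poincaré inequality gives $\|g_z-\Pi g_z\|_{X(Q)}\le C\,|D^kg|(A_zQ)$, so $V$ is bounded. If $g=Uf$, then $g_z=\varphi f(\cdot+z)$ and $\Pi g_z=0$. Hence $VUf=f$. ∎

**Proof of Theorem B.** By Lemma 6 we may work on tori.

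In part 1, a complemented embedding provides operators $T$ and $S$ with $ST$ equal to the identity. Restrict $T$ to $W^{k,1}(G)$ and apply Theorem 4.

In part 2, let $S:C^s(H)\to C^k(G)$ be onto. By the open mapping theorem there is a bounded family $(g_\ell)_{\ell\ne0}$ with $Sg_\ell=|\ell|^{-k}e_\ell$. The conclusion of Theorem 2 fails for $S$, so its hypothesis on the dimensions fails too. ∎

**Proof of Theorem A.** Apply Theorem B in both directions. This gives $r(n,k)=r(m,s)$ and $n=m$. For $n\ge2$ the number $r(n,k)$ is strictly increasing in $k$, so $k=s$.

For $n=1$ the classical isomorphisms give the converse. On $\mathbb T$ and $\mathbb R$, the operator $(1+\partial)^k$ maps $X^k$ onto the corresponding space of measures, integrable functions or continuous functions. On $[0,1]$, use $f^{(k)}$ together with the $k$ initial values, and the fact that these three spaces are isomorphic to their hyperplanes. ∎

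**Proof of Theorem C.** If $n\le m$, then $\mathcal F(\mathbb R^n)\subset\mathcal F(\mathbb R^m)$. Let $n>m$.

We first pass to tori. The map $x\mapsto\sum_z\varphi(x+z)\delta_{x+z}$ is Lipschitz from $G$ to $\mathcal F(\mathbb R^n)$. After subtracting its value at the base point, it linearizes to a right inverse of the natural map $\mathcal F(\mathbb R^n)\to\mathcal F(G)$. So $\mathcal F(G)$ embeds into $\mathcal F(\mathbb R^n)$. By Kaufmann [11, Corollary 3.5], $\mathcal F(\mathbb R^m)\cong\mathcal F([0,1]^m)$, and the latter is a subspace of $\mathcal F(H)$. It therefore suffices to show that no bounded operator
$$(J_1,J_2):\mathcal F(G)\to\mathcal F(H)\oplus Z$$
is bounded below.

Identify the duals of $\mathcal F(G)$ and $\mathcal F(H)$ with the Lipschitz functions of mean zero. For $\ell\ne0$ put
$$\phi_\ell=|\ell|\int_G\cos(\ell\cdot x)\,\delta_x\,dx\in\mathcal F(G).$$
Testing against $\cos(\ell\cdot x)/|\ell|$ gives $\|\phi_\ell\|\ge\frac12$. By the Riemann–Lebesgue lemma applied to gradients, $\phi_\ell\to0$ weakly as $|\ell|\to\infty$. The Schur property then gives $\|J_2\phi_\ell\|\to0$.

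Let $S:C^1(H)\to W^{1,\infty}(G)$ be the complexification of $g\mapsto J_1^*(g-\hat g(0))$. By mollification, smooth functions norm $\mathcal F(H)$. Hence
$$\|J_1\phi_\ell\|\le C\sup_{\|g\|_{C^1}\le1}|\ell|\,|\widehat{Sg}(\ell)| .$$
Apply Theorem 2 with $k=s=1$, where $\dim E=n>m=\dim F$. It gives a sequence $\ell_j$ with $|\ell_j|\to\infty$ and $\|J_1\phi_{\ell_j}\|\to0$. So $(J_1,J_2)$ is not bounded below. ∎

## References

1. G. Alberti, *Rank one property for derivatives of functions with bounded variation*, Proc. Roy. Soc. Edinburgh Sect. A 123 (1993), 239–274.
2. R. J. Aliaga, *Lipschitz-free spaces and purely 1-unrectifiable metric spaces*, arXiv:2606.02918.
3. A. Bonami and S. Poornima, *Nonmultipliers of the Sobolev spaces $W^{k,1}(\mathbb R^n)$*, J. Funct. Anal. 71 (1987), 175–181.
4. J. Bourgain, *The Dunford–Pettis property for the ball-algebras, the polydisc-algebras and the Sobolev spaces*, Studia Math. 77 (1984), 245–253.
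5. A. Brudnyi and Yu. Brudnyi, *On the Banach structure of multivariate BV spaces*, Dissertationes Math. 548 (2020), 1–52.
6. G. De Philippis and F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016), 1017–1039.
7. S. Hamad, *Isometric classification of Sobolev spaces*, arXiv:2611.09577.
8. G. M. Henkin, *Absence of a uniform homeomorphism between spaces of smooth functions of one and of $n$ variables ($n\ge2$)*, Mat. Sb. 74 (1967), 595–607.
9. N. J. Kalton, *The endomorphisms of $L_p$ ($0\le p\le1$)*, Indiana Univ. Math. J. 27 (1978), 353–381.
10. T. Kania and J. Kąkol, *Kwapień's property (K) in Lipschitz-free spaces*, arXiv:2610.36194.
11. P. L. Kaufmann, *Products of Lipschitz-free spaces and applications*, Studia Math. 226 (2015), 213–227.
12. B. Kirchheim and J. Kristensen, *On rank one convex functions that are homogeneous of degree one*, Arch. Ration. Mech. Anal. 221 (2016), 527–558.
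13. S. V. Kislyakov, *Sobolev embedding operators and nonisomorphism of certain Banach spaces*, Funktsional. Anal. i Prilozhen. 9 (1975), no. 4, 22–27.
14. F. Mason, *The Dunford–Pettis property for Lipschitz-free spaces over $\mathbb R^n$*, arXiv:2609.28842.
15. A. Naor and G. Schechtman, *Planar earthmover is not in $L_1$*, SIAM J. Comput. 37 (2007), 804–826.
16. D. Ornstein, *A non-inequality for differential operators in the $L_1$ norm*, Arch. Ration. Mech. Anal. 11 (1962), 40–49.
17. A. Pełczyński and M. Wojciechowski, *Sobolev spaces in several variables in $L^1$-type norms are not isomorphic to Banach lattices*, Ark. Mat. 40 (2002), 363–382.
18. A. Pełczyński and M. Wojciechowski, *Spaces of functions with bounded variation and Sobolev spaces without local unconditional structure*, J. Reine Angew. Math. 558 (2003), 109–157.
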